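\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\begin{document}
\title[Failure of the Henkin--Skoda theorem]{Failure of the Henkin--Skoda
theorem for a class of special domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth, bounded, contractible, pseudoconvex domain, a divisor which
satisfies the Blaschke condition need not be the divisor of a function of the
Nevanlinna class. Thus the theorem of Henkin and Skoda does not extend to
weakly pseudoconvex domains. Our examples have real algebraic boundary of
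finite type in every $\C^n$, $n\geq3$, and $C^\infty$ boundary in $\C^2$; both
dimensions are the least possible. In $\C^3$ the gap is at least a full
logarithm, and it persists for the weighted classes. The method uses logarithms
like those in the weights which Khanh and Zampieri attach to a regular
coordinate domain. We show that the oscillation of these logarithms is
inherited by every function with suitably prescribed zeros.
\newline
MSC: 32A60, 32A22, 32A35, 32T25
\end{abstract}
\maketitle

\section{Introduction}
Zero divisors of the {\it Nevanlinna class} satisfy the {\it Blaschke
condition}; our subject is the converse on weakly pseudoconvex domains. Let
$\Omega=\{r<0\}$ be smooth and bounded. The class $N(\Omega)$ consists of the
holomorphic functions $f$ for which the integrals of $\log^+|f|$ over
$\{r=-\eps\}$ stay bounded as $\eps\searrow0$. For a divisor $Z$, always
supposed effective, the Blaschke condition reads
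\begin{equation}\label{1.1}
\int_Z|r|<\infty,
\end{equation}
where one integrates against the area of $Z$, counted with multiplicities.
Henkin \cite{H77} and Skoda \cite{S76} proved that if $\Omega$ is strongly
pseudoconvex and $H^2(\Omega,\Z)=0$, then every $Z$ which satisfies
\eqref{1.1} is the divisor of some $f\in N(\Omega)$. Dautov and Henkin
\cite{DH78} obtained the analogue for weighted classes. The theorem was
carried over to complex ellipsoids by Bonami and Charpentier \cite{BC82}, and
to pseudoconvex domains of finite type in $\C^2$ by Chang, Nagel and Stein
\cite{CNS92}. It also holds on convex domains of finite type
\cite{BCD98,Cu01,DM01}, on lineally convex domains of finite type
\cite{CDM14}, and on certain domains of infinite type in $\C^2$ \cite{Ha17}.
As far as we know, it has remained open whether it holds on every smooth
bounded pseudoconvex domain, or at least on every one of finite type.

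We answer both questions in the negative. The examples of finite type are
the domains of $\C^3$ given by
\begin{equation}\label{1.2}
|w|^2+|z_1^m|^2+|z_2^q+z_1^p|^2<1,\qquad 2\leq p<m,\quad q\geq2,\quad
(p,q)\neq(2,2).
\end{equation}
They are bounded counterparts of {\it regular coordinate} domains studied by
Catlin and Cho \cite{CC08} and by Khanh and Zampieri \cite{KZ08}. The map
$(z_1^m,z_2^q+z_1^p,w)$ exhibits them as branched covers of the ball, of
degree $mq$; in particular their type is at most $2mq$. For instance, take
$m=4$, $p=3$, $q=2$, and let $Z$ be the union of the hypersurfaces
\begin{equation}\label{1.3}
z_1=j\,(1-w)^2\Big(\log\frac4{1-w}\Big)^3,\qquad j=1,2,3,\dots
\end{equation}
By Theorem~\ref{t1}, $Z$ satisfies \eqref{1.1} but is not the divisor of a
function of $N(\Omega)$. It becomes one when $j$ is allowed to run over all
nonzero integers. Consequently {\it no condition which passes to smaller
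divisors can characterize the divisors of $N(\Omega)$}. Theorem~\ref{t2} gives
a smooth example in $\C^2$. Theorem~\ref{t3} shows that, on the domains
\eqref{1.2}, it is not enough to strengthen \eqref{1.1} by any factor
$o(|\log|r||)$.

Our argument has a point in common with the weights of \cite{KZ08}. These contain the regularized
logarithms of the derivatives of the defining holomorphic functions, divided
by a factor of order $|\log\delta|$ to keep them bounded on a strip of width
$\delta$. We work with similar logarithms, and a factor of that order is our
obstruction. Up to a constant, $M=z_1^{p-2}z_2^{q-2}$ is the product of the
two pure second derivatives of $z_2^q+z_1^p$. We prove that, on the level
$\delta$ and for the measure $|M|\,dV$, the function $\log|M|$ is really
spread over an interval of length $\simeq|\log\delta|$. Now take $F=Mg(w)$. If
$f$ has divisor $\{F=1,2,\dots\}$, then one Fourier coefficient of $\log|f|$
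is essentially $\frac12F\log|F|$. Multiplying $f$ by a unit can only shift
$\log|F|$ by a function of $w$, and so the oscillation of $\log|M|$ cannot be
removed.

The extra logarithm in the growth of entire functions vanishing exactly at the
positive integers goes back to Lindel\"of \cite{L05}, and its detection by
Fourier coefficients to Rubel and Taylor \cite{RT68}. Logarithmic volume
factors at points of finite type were found by Herbort \cite{He83}, in
connection with the Bergman kernel.

\section{Divisors of the Nevanlinna class for a class of special domains}
Let $(z,w)$ be coordinates in $\C^n\times\C$, with $n=1$ or $2$. We consider
domains $\Omega=\{r<0\}$ with
$$
r=|w|^2+P(z)-1,
$$
where $P\geq0$ is smooth, proper and plurisubharmonic, and $P(0)=0$. In each
case $r$ has negative derivative, away from $0$, along a linear contracting
flow; for \eqref{1.2} the flow is $(e^{-q\tau}z_1,e^{-p\tau}z_2,e^{-\tau}w)$.
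Hence $\Omega$ is smooth, bounded, pseudoconvex and contractible. We put
$$
I_\eps(u)=\int_{\{P<1-\eps\}}\frac1{2\pi}\int_{-\pi}^{\pi}
u\big(z,\sqrt{1-\eps-P(z)}\,e^{i\psi}\big)\,d\psi\,dV(z).
$$
By the coarea formula, $\pi I_\eps(u)$ is the integral of $u$ over
$\{r=-\eps\}$ against $d\sigma/|\nabla r|$. Thus $f\in N(\Omega)$ means that
$I_\eps(\log^+|f|)$ is bounded. If $u\geq0$ is plurisubharmonic, then
$I_\eps(u)$ increases as $\eps$ decreases.

There is $\eps_0>0$ such that, for $|\eps|\leq\eps_0$, the Poisson kernel of
$\{r<-\eps\}$ with pole at $0$ is uniformly $\simeq1$, and the Green function
is $\gtrsim-r-\eps$ (see \cite{St72}). Let $f$ be holomorphic near
$\{r\leq-\eps\}$, with divisor $Z_f$ and with $f(0)\neq0$. The Poisson--Jensen
formula then gives
\begin{equation}\label{PJ}
I_\eps\big(\big|\log|f|\big|\big)+\int_{Z_f}(-r-\eps)^+\lesssim
I_\eps(\log^+|f|)+\big|\log|f(0)|\big| .
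\end{equation}
In particular, \eqref{1.1} holds for any $Z\leq Z_f$ when $f\in N(\Omega)$.

We shall use the entire functions
$$
E(\zeta)=\prod_{j\geq1}\Big(1-\frac\zeta j\Big)e^{\zeta/j},\qquad
S(\zeta)=E(\zeta)E(-\zeta)=\frac{\sin\pi\zeta}{\pi\zeta},
$$
and the continuous function $a(t)=\sum_{1\leq j<t}(\frac1j-\frac j{t^2})$,
$t\geq0$. They satisfy
\begin{equation}\label{aS}
\log^+|S(\zeta)|\leq\pi|\zeta|,\qquad |a(t)-\log^+t|\leq1 .
\end{equation}
Finally, when $\Omega$ is given by \eqref{1.2}, we write
$$
M=z_1^{p-2}z_2^{q-2},\qquad \gamma=2-\frac2p-\frac2q\in(0,2),\qquad
|M|\,dV=d\mu_t\,dt,
$$
where $\mu_t$ is the measure $|M|\,d\sigma/|\nabla P|$ on $\{P=t\}$.

\begin{Thm}\label{t1}
Let $\Omega\subset\C^3$ be defined by \eqref{1.2}, and set
$$
g(w)=(1-w)^{-2}\Big(\log\frac4{1-w}\Big)^{-3},\qquad F=M(z)g(w).
$$
Then $Z=\{F\in\{1,2,\dots\}\}$ is a smooth hypersurface which is part of the
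divisor of $S(F)\in N(\Omega)$, and therefore satisfies \eqref{1.1}. However,
no $f\in N(\Omega)$ has divisor $Z$.
\end{Thm}

\begin{proof}
We rely on Lemmas~\ref{l1} and \ref{l2}, which are stated and proved after the
end of this proof. Put $\kappa=pq-p-q>0$. Since
$(qz_1\partial_{z_1}+pz_2\partial_{z_2})F=2\kappa F$, we have $dF\neq0$ on
$Z$. Thus $Z$ is smooth and is the divisor of $E(F)$.

We first show that $S(F)\in N(\Omega)$. In the unit disc,
\begin{equation}\label{g}
|g(w)|\simeq|1-w|^{-2}\Big(\log\frac4{|1-w|}\Big)^{-3}.
\end{equation}
For $w=\sqrt{1-t}\,e^{i\psi}$ and $|\psi|\leq\pi$ we have
$|1-w|\simeq t+|\psi|$. Integrating separately over $|\psi|\leq\sqrt t$ and
$|\psi|\geq\sqrt t$, we find that the mean of $|g|$ on this circle is
$\lesssim t^{-1}(\log\frac4t)^{-3}$. We apply Lemma~\ref{l2}(i) to the shells
$2^{-j}\leq P<2^{1-j}$ and get
$$
I_\eps(|F|)\lesssim\int_{\{P<1\}}\frac{|M|\,dV}{P\,(\log\frac4P)^3}
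\lesssim\sum_{j\geq1}\frac{2^j}{j^3}\cdot\frac j{2^j}<\infty ,
$$
uniformly in $\eps>0$. By \eqref{aS}, $S(F)\in N(\Omega)$.

Now let $f$ be any holomorphic function with divisor $Z$; note that
$f(0)\neq0$. Let $\T$ be the unit circle. The group
$$
G_0=\{(\lambda_1,\lambda_2)\in\T^2:\ \lambda_1^p=\lambda_2^q\}
$$
acts on $z$ and preserves $P$. We have $F\circ\lambda=\chi(\lambda)F$ for
$\chi(\lambda)=\lambda_1^{p-2}\lambda_2^{q-2}$, and we say that $F$ {\it has
character} $\chi$. On the subgroup $\{(e^{iq\theta},e^{ip\theta})\}$ this
character equals $e^{2i\kappa\theta}$. Hence $\chi(G_0)=\T$. For the same
reason no monomial, and so no nonzero holomorphic function, has character
$\bar\chi$.

A monomial $z^\beta w^j$ has character $\chi$ exactly when
$\beta-(p-2,q-2)\in\Z\cdot(p,-q)$. As $\beta_1,\beta_2\geq0$, this forces
$\beta=(p-2,q-2)$. Let $h$ be holomorphic in $\Omega$ with character $\chi$.
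By Taylor expansion at $0$ and the identity theorem, $h$ is the product of $M$
and a holomorphic function of $w$ in the unit disc, the latter being a
multiple of $\partial_{z_1}^{p-2}\partial_{z_2}^{q-2}h(0,w)$. Since $g$ has no
zeros, $h=c(w)F$.

We can therefore apply Lemma~\ref{l1} to the single function $F$. It yields a
function $c(w)$ such that
$$
2I_\eps\big(\big|\log|f|\big|\big)\geq
\int_0^{1-\eps}\frac1{2\pi}\int_{-\pi}^\pi|g(w)|
\int\big|a(|g(w)||M|)+c(w)\big|\,d\mu_t\,d\psi\,dt,
$$
where $w=\sqrt{1-\eps-t}\,e^{i\psi}$. We keep only the range
$\eps\leq t\leq t_1$, $|\psi|\leq t$, with $t_1$ small and fixed. There
$|1-w|\simeq t$, and \eqref{g} gives
$$
|g(w)|\simeq t^{-2}|\log t|^{-3},\qquad |g(w)|\geq t^{-\gamma/2}.
$$
In the inner integral $w$ is constant, so that Lemma~\ref{l2}(ii) bounds it
from below by a multiple of $|\log t|^2$. It follows that
$$
I_\eps\big(\big|\log|f|\big|\big)\gtrsim\int_\eps^{t_1}\frac{dt}{t\,|\log t|}
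\longrightarrow\infty\qquad\text{as }\eps\searrow0 .
$$
By \eqref{PJ}, $f\notin N(\Omega)$.
\end{proof}

We still owe the two lemmas. The first is stated for a family of functions,
because this is needed in Theorems~\ref{t2} and \ref{t3}.

\begin{Lem}\label{l1}
Let $G$ be a closed group of diagonal unitary maps which preserve $r$. Let
$\{F_k\}$ be a finite or countable family of holomorphic functions on
$\Omega$ such that $\sum|F_k|$ converges locally uniformly. Suppose that $F_k$
has character $\chi_k$, and that
\begin{enumerate}
\item[(a)] $\chi_k(G)=\T$;
\item[(b)] $\chi_k$ is not an integer power of $\chi_j$ for $j\neq k$;
\item[(c)] no nonzero holomorphic function on $\Omega$ has character
$\bar\chi_k$.
\end{enumerate}
If $f$ has the same divisor as $\prod_kE(F_k)$, then there are holomorphic
functions $h_k$, of character $\chi_k$, such that
$$
I_\eps\big(|F_k\,a(|F_k|)+h_k|\big)\leq2I_\eps\big(\big|\log|f|\big|\big)
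\qquad\text{for all $k$ and }0<\eps<1 .
$$
\end{Lem}

\begin{proof}
We begin with the identity
\begin{equation}\label{four}
\frac1{2\pi}\int_{-\pi}^\pi\log|E(e^{i\theta}\zeta)|\,e^{-i\theta}d\theta
=\frac\zeta2\,a(|\zeta|).
\end{equation}
The factor $e^{\zeta/j}$ of $E$ contributes $\frac\zeta{2j}$ to the left side.
The factor $1-\frac\zeta j$ contributes $-\frac\zeta{2j}$ when
$|\zeta|\leq j$, and $-\frac j{2\bar\zeta}=-\frac{j\zeta}{2|\zeta|^2}$ when
$|\zeta|>j$; this is seen by expanding the logarithm in powers of $\zeta/j$ or
$j/\zeta$. Summation over $j$ gives \eqref{four}.

The product $\prod E(F_k)$ converges because $E(\zeta)=1+O(\zeta^2)$. As
$\Omega$ is simply connected, $f=e^h\prod E(F_k)$ with $h$ holomorphic. Thus
$$
\log|f|=\Re h+\sum_j\log|E(F_j)|,
$$
and the tail of the series converges uniformly on every orbit of $G$. We
compose with $\lambda\in G$, multiply by $\bar\chi_k(\lambda)$, and integrate
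against the Haar probability measure $d\lambda$.

By (a) and \eqref{four}, the term $j=k$ gives $\frac12F_ka(|F_k|)$. For
$j\neq k$, the function $\lambda\mapsto\log|E(\chi_j(\lambda)F_j)|$ lies in
the $L^2$-span of the powers of $\chi_j$, and gives $0$ by (b). The integral
$\int h\circ\lambda\;\chi_k\,d\lambda$ is holomorphic of character
$\bar\chi_k$, and so it vanishes by (c). Hence $\Re h$ gives $\frac12h_k$,
where $h_k=\int h\circ\lambda\;\bar\chi_k\,d\lambda$. We conclude that
$$
|F_k\,a(|F_k|)+h_k|\leq2\int_G\big|\log|f\circ\lambda|\big|\,d\lambda .
$$
It remains to apply $I_\eps$, which is invariant under $G$.
\end{proof}

The second lemma measures the oscillation of $\log|M|$.

\begin{Lem}\label{l2}
Let $P=|z_1^m|^2+|z_2^q+z_1^p|^2$, with exponents as in \eqref{1.2}.
\begin{enumerate}
\item[(i)] For $0<t\leq2$ we have
$\int_{\{P<t\}}|M|\,dV\lesssim t\log\frac4t$.
\item[(ii)] There is $t_0>0$ such that, uniformly for $t\leq t_0$,
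$A\geq t^{-\gamma/2}$ and $c\in\C$,
$$
\int\big|a(A|M|)+c\big|\,d\mu_t\gtrsim|\log t|^2 .
$$
\end{enumerate}
\end{Lem}

\begin{proof}
Put $x=z_1^p$ and $y=z_2^q+z_1^p$. Then
$$
P=|x|^{2m/p}+|y|^2,\qquad |M|=|x|^{1-2/p}\,|y-x|^{1-2/q}.
$$
The map $z\mapsto(x,y)$ has degree $pq$ and real Jacobian
$|pq\,z_1^{p-1}z_2^{q-1}|^2$. It therefore carries $|M|\,dV$ to
\begin{equation}\label{push}
\frac1{pq}\,\frac{dA(x)\,dA(y)}{|x|\,|y-x|},
\end{equation}
where $dA$ is planar area. On $\{P<t\}$ we have $|x|<2$ and $|y|<\sqrt t$. The
integral of $|x|^{-1}|y-x|^{-1}$ over $|x|<2$ is $\lesssim\log\frac4{|y|}$,
and integration in $y$ proves (i).

For (ii) we keep only the part of $\{P=t\}$ on which $s=\log|x|$ belongs to
$$
J_t=\Big(\log2+\frac12\log t,\ \frac p{2m}\log t\Big).
$$
Since $p<m$, the length of $J_t$ is $\simeq|\log t|$ for small $t$. On this
part $0<|y|<\sqrt t<\frac12|x|$, so that $|y-x|\simeq|x|$. We use
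$(t,s,\arg x,\arg y)$ as coordinates; the two angles are unrestricted. For
fixed $x$ we have $dA(y)=\frac12dt\,d\arg y$. Hence \eqref{push} shows that
the image of $\mu_t$ is $\simeq ds\,d\arg x\,d\arg y$.

Moreover $|M|\simeq e^{\gamma s}\geq t^{\gamma/2}$, whence $A|M|\gtrsim1$. By
\eqref{aS},
$$
a(A|M|)=\log A+\gamma s+O(1).
$$
For every interval $J$ and every $c'\in\C$ we have
\begin{equation}\label{osc}
\int_J|s+c'|\,ds\geq\frac{|J|^2}4 .
\end{equation}
The integral in (ii) is therefore $\gtrsim\frac\gamma4|J_t|^2-C|J_t|$, and
this is $\gtrsim|\log t|^2$ when $t$ is small.
\end{proof}

We pass to dimension two, where \cite{CNS92} rules out examples of finite
type. The role of the curve $z_2^q+z_1^p=0$ is taken by long annuli on which
$P$ is almost linear in $\log|z|$.

\begin{Thm}\label{t2}
There is a bounded, pseudoconvex, complete Reinhardt domain
$\Omega\subset\C^2$ with $C^\infty$ boundary, strongly pseudoconvex except
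along one circle, with the following property. There is a divisor $Z$, made of
parallel complex lines, which is part of the divisor of a nonzero function of
$N(\Omega)$, and so satisfies \eqref{1.1}, but which is not the divisor of any
function of $N(\Omega)$.
\end{Thm}

\begin{proof}
Choose $\ell\in C^\infty(\R)$ with $\ell=0$ on $(-\infty,0]$, such that
$\ell''$ is a probability density of mean $1$ which is positive on
$(0,\infty)$. Then $s-1\leq\ell(s)\leq s^+$. Put $\rho_0=1$ and
$\rho_k=e^{-k^3}\rho_{k-1}$, and define
$$
P(z)=\sum_{k\geq0}\frac4{N_k}\,\ell\Big(\log\frac{|z|}{\rho_k}\Big),
\qquad z\in\C .
$$
Here $N_0<N_1<\cdots$ are primes, chosen so large that the series converges in
$C^\infty_{\rm loc}(\C)$ and that
\begin{equation}\label{Nk}
N_k\geq k^6,\qquad\sum_{j>k}\frac1{N_j}\log\frac1{\rho_j}\leq\frac1{N_k}.
\end{equation}
The function $P$ is radial, proper and flat at $0$. For $z\neq0$ it has
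positive radial derivative and positive Laplacian. Thus
$\Omega=\{|w|^2+P<1\}$ is smooth and is strongly pseudoconvex off the circle
$\{z=0,\ |w|=1\}$. For $k\geq1$ we set
$$
F_k=k^{-5}\rho_k^{-2}\,w^{N_k},
$$
and we let $Z$ be the divisor of $\prod_kE(F_k)$.

Fix $k$ and write $s=\log(|z|/\rho_k)$, so that
$dA(z)=\rho_k^2e^{2s}ds\,d\arg z$. The terms of index $k$ and $k-1$ give
$\frac12N_kP\geq2\ell(s)+2\ell(s-k^3)$. On $\partial\Omega$ we have
$|w|^{N_k}=(1-P)^{N_k/2}\leq e^{-N_kP/2}$, and so
$$
I_0(|F_k|)\lesssim k^{-5}\int_\R e^{2s-2\ell(s)-2\ell(s-k^3)}ds
\lesssim k^{-2}.
$$
Hence $\sum|F_k|$ converges in $L^1(\Omega)$, and also locally uniformly by
the mean value inequality. By \eqref{aS}, $\prod_kS(F_k)\in N(\Omega)$, and
$Z$ is part of its divisor.

Next, suppose that $k$ is large and $0\leq s\leq k^3$. The terms of $P$ of
index less than $k$ vanish, and by \eqref{Nk} those of index greater than $k$
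add up to at most $4/N_k$. Thus $\frac14N_kP=s+O(1)$ and $N_kP^2=O(1)$. It
follows that $|w|^{N_k}\simeq e^{-2s}$ on this part of $\partial\Omega$, and
$$
|F_k|\simeq k^{-5}\rho_k^{-2}e^{-2s}\geq k^{-5}\rho_{k-1}^{-2}\geq1 .
$$
Therefore $|F_k|\,dA\simeq k^{-5}ds\,d\arg z$, while $a(|F_k|)$ equals
$-2s+O(1)$ plus a constant. From \eqref{osc} we get
\begin{equation}\label{low2}
I_0\big(|F_k|\,\big|a(|F_k|)+c\big|\big)\gtrsim k^{-5}(k^3)^2=k
\qquad\text{for every }c\in\C .
\end{equation}

Let $f$ have divisor $Z$. We apply Lemma~\ref{l1} with $G=\T^2$ and
$\chi_k(\lambda)=\lambda_2^{N_k}$. Conditions (a) and (c) are clear, and (b)
holds because the $N_k$ are distinct primes. A holomorphic function of
character $\chi_k$ is a constant multiple of $w^{N_k}$, so $h_k=c_kF_k$. The
integrand of \eqref{low2} is continuous on $\bar\Omega$. Letting
$\eps\searrow0$ we obtain
$\liminf I_\eps(|\log|f||)\gtrsim k$ for every large $k$. By \eqref{PJ},
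$f\notin N(\Omega)$.
\end{proof}

Our last theorem returns to the domains \eqref{1.2}. It quantifies the failure
and includes the classes of Dautov and Henkin. We put
$$
\|u\|_{-1}=\sup_{0<\eps\leq\eps_0}I_\eps(|u|),\qquad
\|u\|_\alpha=\int_0^1I_\eps(|u|)\,\eps^\alpha d\eps
=\frac1\pi\int_\Omega|u|\,|r|^\alpha dV\quad(\alpha>-1).
$$
We denote by $N_\alpha(\Omega)$ the class of holomorphic $f$ with
$\|\log^+|f|\|_\alpha<\infty$; thus $N_{-1}=N$. If $f\in N_\alpha(\Omega)$ and
$f(0)\neq0$, then \eqref{PJ} gives $\|\log|f|\|_\alpha<\infty$, as well as the
weighted Blaschke condition $\int_{Z_f}|r|^{\alpha+2}<\infty$.

\begin{Thm}\label{t3}
Let $\Omega$ be defined by \eqref{1.2} and let $\alpha\geq-1$. Let
$\omega:(0,1]\to[1,\infty)$ be nonincreasing, with $\omega(t)=o(|\log t|)$ as
$t\searrow0$. Then there is a divisor $Z$ such that
\begin{equation}\label{wB}
\int_Z|r|^{\alpha+2}\,\omega(|r|)<\infty,
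\end{equation}
which is part of the divisor of a nonzero function of $N_\alpha(\Omega)$, but
is not the divisor of any function of $N_\alpha(\Omega)$.
\end{Thm}

\begin{proof}
Choose integers $N_1<N_2<\cdots$, with $N_1$ large, such that
$$
\eta_k:=\frac k{\log N_k}\quad\text{satisfies}\quad
\eta_k\,\omega(N_k^{-2})\leq k^{-2}.
$$
We put
$$
F_k=A_kM(z)w^{N_k},\qquad A_k=\frac{\eta_kN_k^{\alpha+2}}{\log N_k},
$$
we let $Z_k$ be the divisor of $E(F_k)$ in $\Omega$, and we set $Z=\sum Z_k$.
When $k$ is fixed we write $N$ for $N_k$; no implied constant depends on $k$.

On $\{r=-\eps\}$ we have $|w|^N\leq e^{-N(\eps+P)/2}$. Lemma~\ref{l2}(i),
applied to the sets $\{P<j/N\}$, gives
$\int_{\{P<2\}}|M|e^{-NP/2}dV\lesssim N^{-1}\log N$. Hence
\begin{equation}\label{up3}
I_\eps(|F_k|)\lesssim\eta_kN^{\alpha+1}e^{-N\eps/2}\qquad
\text{for }\eps\geq-1/N .
\end{equation}
In particular $\|F_k\|_\alpha\lesssim\eta_k\leq k^{-2}$. As before,
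$\sum|F_k|$ converges locally uniformly, $\prod S(F_k)\in N_\alpha(\Omega)$,
and $Z$ is part of the divisor of this product.

We check \eqref{wB}. Apply \eqref{PJ} to the entire function $S(F_k)$, which
equals $1$ at the origin, at the level $\eps-1/N$. By \eqref{aS} and
\eqref{up3},
$$
\operatorname{area}\big(Z_k\cap\{r<-\eps\}\big)\lesssim
N\,I_{\eps-1/N}(|F_k|)\lesssim\eta_kN^{\alpha+2}e^{-N\eps/2}
$$
for $0\leq\eps\leq\eps_0$. The same bound holds for $\eps>\eps_0$: since $N$
is large, $|F_k|<1$ on $\{r\leq-\eps_0\}$, and $Z_k$ does not meet this set.
Integration against $\eps^{\alpha+1}d\eps$ yields
$\int_{Z_k}|r|^{\alpha+2}\lesssim\eta_k$. Thus the part of $Z_k$ where
$|r|>N^{-2}$ contributes $\lesssim\eta_k\,\omega(N^{-2})$ to \eqref{wB}. On the
remaining part,
$$
|r|^{\alpha+2}\omega(|r|)\lesssim|r|^{(\alpha+2)/2}\leq N^{-\alpha-2},
$$
and the area bound with $\eps=0$ shows that the contribution is
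$\lesssim\eta_k$. Both quantities are at most $k^{-2}$, and \eqref{wB}
follows.

Finally, let $f$ have divisor $Z$. We use Lemma~\ref{l1} with $G=G_0\times\T$
and $\chi_k=\chi\cdot\lambda_3^{N_k}$, where $G_0$ and $\chi$ are as in the
proof of Theorem~\ref{t1}. Conditions (a) and (c) were checked there. If
$\chi_k=\chi_j^\nu$, then $\chi=\chi^\nu$, so that $\nu=1$ and $j=k$; this is
(b). The only monomial of character $\chi_k$ is $Mw^{N_k}$, and so
$h_k=c_kF_k$ with $c_k$ constant.

Let $0<\eps\leq1/N$ and $1/N\leq t\leq2/N$. At the points where $r=-\eps$ and
$P=t$, the modulus $|w|$ is constant and $|w|^N\simeq1$. Since
$A_k\geq N(\log N)^{-2}$ and $\gamma<2$, we have $A_k|w|^N\geq t^{-\gamma/2}$.
Lemmas~\ref{l1} and \ref{l2}(ii) now give
$$
I_\eps\big(\big|\log|f|\big|\big)\gtrsim A_k\int_{1/N}^{2/N}|\log t|^2dt
\simeq k\,N^{\alpha+1}\qquad\text{for }0<\eps\leq1/N .
$$
Therefore $\|\log|f|\|_\alpha\gtrsim k$ for every $k$, and
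$f\notin N_\alpha(\Omega)$.
\end{proof}

The weighted case takes care of all higher dimensions, through the
subordination argument of Amar \cite{A78}.

\begin{Cor}
For every $n\geq3$ there is a bounded, contractible, pseudoconvex domain in
$\C^n$, with smooth real algebraic boundary of finite type, on which some
divisor satisfies the Blaschke condition and is not the divisor of a function
of the Nevanlinna class.
\end{Cor}

\begin{proof}
For $n=3$ this is Theorem~\ref{t1}. For $n=3+d$, $d\geq1$, let
$\Omega=\{r<0\}$ be as in \eqref{1.2}, and define $\tilde\Omega$ by
$\tilde r=|w'|^2+r<0$, with $w'\in\C^d$. This is again a smooth contractible
branched cover of the ball. For $u\geq0$ plurisubharmonic on $\tilde\Omega$,
polar coordinates in $w'$ and the mean value inequality give
$$
\int_{\{\tilde r=-\eps\}}u\,\frac{d\sigma}{|\nabla\tilde r|}\geq
c_d\int_{\{r<-\eps\}}u(z,w,0)\,(-r-\eps)^{d-1}dV,
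$$
with equality if $u$ does not depend on $w'$. Hence
$N_{d-1}(\Omega)\subset N(\tilde\Omega)$, and restriction to $w'=0$ maps
$N(\tilde\Omega)$ into $N_{d-1}(\Omega)$.

Take $Z$ from Theorem~\ref{t3} with $\alpha=d-1$ and $\omega=1$, and let
$\tilde Z=(Z\times\C^d)\cap\tilde\Omega$. It is part of the divisor of a
nonzero function of $N(\tilde\Omega)$, and so it satisfies the Blaschke
condition. A function of $N(\tilde\Omega)$ with divisor $\tilde Z$ would
restrict to a function of $N_{d-1}(\Omega)$ with divisor $Z$, which is
impossible.
\end{proof}

\begin{Rem}
All our divisors are contained in divisors of Nevanlinna functions. We do not
know whether this is so for every divisor which satisfies \eqref{1.1}. Nor do
we know whether Theorem~\ref{t3} remains true for $\omega(t)=1+|\log t|$.
\end{Rem}

\begin{Exa}
The lowest degree allowed in \eqref{1.2} is reached by
$$
|w|^2+|z_1^3|^2+|z_2^3+z_1^2|^2<1 .
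$$
In this case $M=z_2$ and $\gamma=\frac13$, and the interval $J_t$ has length
$\frac16|\log t|-\log2$. The hypersurfaces
$z_2=j(1-w)^2(\log\frac4{1-w})^3$ form the divisor of a Nevanlinna function
for $j\in\Z\setminus\{0\}$, and do not for $j=1,2,\dots$
\end{Exa}

\end{document}
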